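\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rema}{Remark}[section]

\numberwithin{equation}{section}

\def\ep{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Harnack inequality for anisotropic equations]{Harnack inequality and Liouville theorem for anisotropic divergence type equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all the exponents $1<p_1\le\dots\le p_N$ for which Harnack inequality, in its intrinsic form, is valid for elliptic equations with anisotropic growth and measurable coefficients. The model is
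\[
\sum_{i=1}^N\partial_i\big(a(x)|\partial_iu|^{p_i-2}\partial_iu\big)=0,\qquad \Lambda^{-1}\le a\le\Lambda .
\]
The inequality holds for every $\Lambda$ if and only if $p_1=p_N$ or $\sum_i1/p_i\le1$, and the same is true of Liouville theorem for nonnegative solutions. For all other exponents there is a nonconstant, nonnegative, Lipschitz continuous solution in $\R^N$, with a coefficient that takes only two values. If instead $\Lambda$ is fixed, Harnack inequality holds as soon as $p_N-p_1$ is small.

We also show that for the corresponding parabolic equations the intrinsic Harnack inequality fails, for a suitable coefficient, whenever $p_1<p_N$.
\end{abstract}

\maketitle

\section{Introduction}\label{sect-intro}

The anisotropic $p$-laplacian,
\[
\sum_{i=1}^N\partial_i\big(|\partial_iu|^{p_i-2}\partial_iu\big),\qquad 1<p_1\le\dots\le p_N<\infty,
\]
is an operator with non-standard growth whose exponent depends on the direction, and not on the point as it does for the $p(x)$-laplacian. It describes diffusion in media that obey a different power law along each axis (see \cite{AS}).

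Our subject is the equation
\begin{equation}\label{model}
\sum_{i=1}^N\partial_i\big(a(x)|\partial_iu|^{p_i-2}\partial_iu\big)=0,
\end{equation}
where $a$ is measurable and $\Lambda^{-1}\le a\le\Lambda$. More generally, we consider
\begin{equation}\label{general}
\dv A(x,u,\nabla u)=0\quad\mbox{in}\quad\Omega
\end{equation}
under the following structure conditions, in which $\Phi(\xi)=\sum_i|\xi_i|^{p_i}$:
\begin{enumerate}
\item $A(x,s,\xi)\cdot\xi\ge\Lambda^{-1}\Phi(\xi)$.
\item $|A_i(x,s,\xi)|\le\Lambda\,\Phi(\xi)^{1-1/p_i}$ for $i=1,\dots,N$.
\end{enumerate}

If the exponents coincide, nonnegative solutions satisfy Harnack inequality by the theorems of Moser \cite{M1} and Serrin \cite{S}. It is a long-standing question whether this remains so for different exponents. We refer to the survey \cite{MV} and to the introductions of \cite{CSV} and \cite{ACC}.

Let us first say which inequality is meant. A multiple of a solution need not be a solution, so that the shape of the sets has to be adapted to the size of $u$. The invariances of the equation lead to
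\[
K=K^\lambda_\rho(x_0)=\big\{x\in\R^N:\ |x_i-x_{0,i}|<\lambda\rho^{1/p_i},\ i=1,\dots,N\big\},\qquad\lambda,\rho>0 .
\]
We call $K$ a \emph{box of level $\lambda$}, and we write $LK$ for the concentric box with sides $L$ times as long. We say that \emph{Harnack inequality holds with constants $C$ and $L$} if, for every nonnegative weak solution $u$ in $\Omega$, every $\lambda>0$ and every box $K$ of level $\lambda$ with $LK\subset\Omega$,
\begin{equation}\label{harnack}
\inf_Ku\le\lambda\quad\Longrightarrow\quad\sup_Ku\le C\lambda .
\end{equation}
For equal exponents this is the classical inequality. In general, if $u$ is continuous and $u(x_0)>0$, the choices $\lambda=u(x_0)$ and $\lambda=u(x_0)/(2C)$ give the upper and the lower bound that are known as the intrinsic Harnack inequality.

\smallskip

We now recall the earlier work that is closest to this question. Let $\bar p$ be the harmonic mean of the exponents. Solutions are locally bounded if $\bar p<N$ and $p_N\le N\bar p/(N-\bar p)$ (\cite{FS}), and they may be unbounded otherwise (\cite{G}, \cite{Ma}). With measurable coefficients, bounded solutions are H\"older continuous if $p_N-p_1$ is small in terms of the data (\cite{DGV2}). For continuity in the case $\bar p=N$ see \cite{SSY}.

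For $a\equiv1$, the intrinsic Harnack inequality was proved in \cite{CMV} in the range $2<p_i<\bar p(1+1/N)$, even for the parabolic equation. More recently, Byun and Kim \cite{BK} obtained it for viscosity solutions of anisotropic equations in nondivergence form. Their result covers \eqref{model} with $a\equiv 1$, under a condition on the exponents that they show to be sharp in that case. These methods do not apply to divergence type equations with measurable coefficients.

Measurable coefficients in some of the directions are allowed in \cite{CSV} and \cite{BCSV}. There, the operator is the exact laplacian in $s$ variables plus an operator with $p$-growth, $p<2$, in the remaining ones, and Harnack inequality is proved when $p+(N-s)(p-2)>0$. See also \cite{CGS} for the anisotropic Trudinger equation, in which powers of $u$ restore the homogeneity.

\smallskip

In view of these results one might expect Harnack inequality for \eqref{general} whenever the exponents are not too far apart, in a range that does not depend on $\Lambda$. Our main theorem gives the exact range, and shows that this is not the case.

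\begin{theo}\label{main}
Let $N\ge2$ and $1<p_1\le\dots\le p_N<\infty$. The following are equivalent.
\begin{enumerate}
\item[(a)] For every $\Lambda\ge1$ there exist $C$ and $L$ such that Harnack inequality holds with these constants for all the equations \eqref{general} that satisfy (1), (2).
\item[(b)] For every $\Lambda\ge1$ and every $A$ that satisfies (1), (2), the nonnegative weak solutions to \eqref{general} in $\R^N$ are constant.
\item[(c)] For every measurable $a$ that takes only two positive values, the nonnegative Lipschitz continuous weak solutions to \eqref{model} in $\R^N$ are constant.
\item[(d)] Either $p_1=p_N$, or $\sum_{i=1}^N\frac1{p_i}\le1$ (that is, $\bar p\ge N$).
\end{enumerate}
\end{theo}

For instance, Moser's theorem is lost for the exponents $(2,\dots,2,2+\ep)$, for every $\ep>0$ and every $N\ge3$. Observe that this is not due to a lack of regularity, since the solutions in (c) are Lipschitz continuous.

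The answer is different if the ellipticity is fixed before the exponents.

\begin{theo}\label{gap-intro}
Let $N\ge2$, $\Lambda\ge1$ and $1<p_*\le p^*<\infty$. There exist $\ep>0$ and $C$, depending only on these numbers, such that Harnack inequality holds for \eqref{general} with constants $C$ and $L=10$ whenever $p_*\le p_1\le p_N\le p^*$ and $p_N-p_1\le\ep$.
\end{theo}

By Theorem \ref{main}, the dependence of $\ep$ on $\Lambda$ is unavoidable when $\bar p<N$.

\smallskip

Finally, we consider the parabolic equation
\begin{equation}\label{parabolic}
u_t=\sum_{i=1}^N\partial_i\big(a(x,t)|\partial_iu|^{p_i-2}\partial_iu\big).
\end{equation}
Here the intrinsic Harnack inequality reads
\begin{equation}\label{harnack-par}
C^{-1}\sup_{K^\lambda_\rho(x_0)}u(\cdot,t_0-c\lambda^2\rho)\le\lambda\le C\inf_{K^\lambda_\rho(x_0)}u(\cdot,t_0+c\lambda^2\rho),\qquad\lambda=u(x_0,t_0)>0,
\end{equation}
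provided that the domain contains a large enough cylinder around $(x_0,t_0)$. It holds with measurable coefficients if $p_1=p_N>2N/(N+1)$ (\cite{M2}, \cite{DGV1}) and, as we said, for $a\equiv1$ in the range of \cite{CMV}. We prove that there is no anisotropic case in which it holds for all measurable coefficients, not even when $\bar p\ge N$.

\begin{theo}\label{par-intro}
Let $N\ge2$ and $p_1<p_N$. There exist a measurable $a$ that takes only two positive values and a continuous weak solution $u\ge0$ to \eqref{parabolic} in $\R^N\times\R$ with the following property. For any $c,C>0$, each of the two inequalities in \eqref{harnack-par} is false for some $(x_0,t_0)$ and $\rho$.
\end{theo}

Let us comment on the proofs. Our starting point is an idea from Wolanski's paper \cite{W} on the $p(x)$-laplacian. There, Moser's iteration is run with the smallest exponent $p_-$, the excess $u^{p(x)-p_-}$ is treated as a coefficient, and the constant is seen to depend on the size $M$ of the solution only through $M^{p_+-p_-}$. In Section \ref{sect-gap} we do the same with the factors $u^{p_i-p_1}$. For a small gap this gives one constant for all the solutions below a very large threshold, and we then remove the threshold by an argument on chains of boxes. Section \ref{sect-large} contains the case $\bar p\ge N$, which is the simplest one.

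The factors $u^{p_N-p_i}$ are also what the counterexamples are built from. In Sections \ref{sect-elliptic} and \ref{sect-parabolic} we define a function $u$ by means of its level sets, and we find an explicit flux for it that has the right size and makes a uniformly acute angle with $\nabla u$ in the intrinsic scale. The passage from such a pair to a solution of \eqref{model} or \eqref{parabolic} is done beforehand, in Section \ref{sect-flux}, by convex integration.

\section*{\bf Notation and assumptions}

We always have $N\ge2$. We write $Q_r=(-r,r)^N$, and $\sup$, $\inf$ are essential. The symbols $\nabla$ and $\dv$ refer to the space variables. By $f\asymp g$ we mean that $f/g$ lies between two positive constants.

\subsection*{Assumptions on the exponents}
The exponents are constant and ordered, $1<p_1\le\dots\le p_N<\infty$. We put
\[
p_-=p_1,\qquad p_+=p_N,\qquad S=\sum_{i=1}^N\frac1{p_i},\qquad T(\xi)=\big(|\xi_i|^{p_i-2}\xi_i\big)_{i=1}^N .
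\]
Thus, \eqref{model} is \eqref{general} with $A=a(x)T(\xi)$, and this field satisfies (1) and (2).

\subsection*{Definition of weak solution}
The field $A$ is a Carath\'eodory function.

\begin{defi}
A weak solution to \eqref{general} is a function $u\in L^\infty_{loc}(\Omega)\cap W^{1,1}_{loc}(\Omega)$ with $\Phi(\nabla u)\in L^1_{loc}(\Omega)$ that satisfies the equation in the sense of distributions. Weak solutions to \eqref{parabolic} are defined in the same way, with weak derivatives required only in the space variables.
\end{defi}

By (2) and mollification, every compactly supported $\phi\in W^{1,1}(\Omega)$ with $\Phi(\nabla\phi)\in L^1(\Omega)$ is an admissible test function in \eqref{general}.

\subsection*{Rescaling}
Let $u$ be a weak solution to \eqref{general} and $K=K_\rho^\lambda(x_0)$. Then,
\begin{equation}\label{rescaling}
\bar u(x)=\lambda^{-1}u\big(x_{0,1}+\lambda\rho^{1/p_1}x_1,\dots,x_{0,N}+\lambda\rho^{1/p_N}x_N\big)
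\end{equation}
solves an equation that satisfies (1), (2) with the same $\Lambda$. In fact, $\partial_i\bar u=\rho^{1/p_i}\partial_iu$ and the new field has components $\rho^{1-1/p_i}A_i$. This change of variables takes $LK$ to $Q_L$, and boxes of level $\mu\lambda$ to boxes of level $\mu$.

\section{Harnack inequality for equations with nearby exponents}\label{sect-gap}

Here we prove Theorem \ref{gap-intro}, by means of three lemmas. We assume that $p_*\le p_-\le p_+\le p^*$, and we call $N,\Lambda,p_*,p^*$ the data.

\begin{lemm}[Caccioppoli type estimate]\label{caccioppoli-lemma}
Let $u\ge0$ be a weak solution to \eqref{general} and $v=u+1$. If $\gamma\ne0$ and $\eta\in C_0^\infty(\Omega)$, $0\le\eta\le1$, then
\begin{equation}\label{caccioppoli}
\int v^{\gamma-1}\Phi(\nabla v)\eta^{p_+}\le C\sum_{i=1}^N|\gamma|^{-p_i}\int v^{\gamma-1+p_i}|\partial_i\eta|^{p_i},
\end{equation}
where $C$ depends only on the data.
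\end{lemm}

\begin{proof}
Call $I$ the left hand side, which is finite. We test with $v^\gamma\eta^{p_+}$ and use (1), (2) and $\eta^{p_+-1}\le\eta^{p_+(1-1/p_i)}$. This gives
\[
\begin{aligned}
I&\le\frac{p_+\Lambda^2}{|\gamma|}\sum_i\int v^\gamma\eta^{p_+-1}\Phi(\nabla v)^{1-1/p_i}|\partial_i\eta|\\
&\le p_+\Lambda^2\sum_iI^{1-1/p_i}\Big(|\gamma|^{-p_i}\int v^{\gamma-1+p_i}|\partial_i\eta|^{p_i}\Big)^{1/p_i},
\end{aligned}
\]
and \eqref{caccioppoli} follows from Young inequality.
\end{proof}

The next lemma is the analogue of the Harnack inequality of \cite{W}. In that paper the oscillation of the exponent is small on small balls, and the John--Nirenberg lemma can be used. This is not so here. We use instead the argument of Bombieri and Giusti \cite{BG}, in the form of \cite{M3}, which needs a logarithmic estimate at one scale only.

\begin{lemm}[Harnack inequality with a constant that depends on $u$]\label{harnack-M}
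Let $u\ge0$ be a weak solution to \eqref{general} in $Q_4$ with $v=u+1\le M$, and let $m\ge M^{p_+-p_-}$. Then,
\[
\sup_{Q_1}v\le C\inf_{Q_1}v,
\]
where $C$ depends only on the data and on $m$.
\end{lemm}

\begin{proof}
In this proof $C$ depends only on the data and $m$. Let $\kappa=\frac N{N-1}$ and
\[
\cB=\big\{\pm(p_--1)\kappa^{j+1/2}:\ j\in\Z\big\}.
\]
For $\beta\in\cB\cup\{0\}$, the number $\gamma=\beta+1-p_-$ satisfies $|\gamma|\ge(p_*-1)(1-\kappa^{-1/2})$.

Let $1\le r<s\le4$ and take $\eta\in C_0^\infty(Q_s)$ with $0\le\eta\le1$, $\eta=1$ in $Q_r$ and $|\nabla\eta|\le C/(s-r)$. We have $|\nabla v|^{p_-}\le C(1+\Phi(\nabla v))$ and $1\le v^{p_i}\le m\,v^{p_-}$. So, \eqref{caccioppoli} yields
\begin{equation}\label{frozen}
\int v^{\beta-p_-}|\nabla v|^{p_-}\eta^{p_+}\le\frac C{(s-r)^{p^*}}\int_{Q_s}v^\beta .
\end{equation}
For $g=v^{\beta/p_-}\eta^{p_+}$, Sobolev inequality in $W_0^{1,1}$ gives $\|g^{p_-}\|_{L^\kappa}\le C\int(g^{p_-}+|\nabla g|^{p_-})$. Hence,
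\[
\Big(\int_{Q_r}v^{\kappa\beta}\Big)^{1/\kappa}\le C\,\frac{(1+|\beta|)^{p^*}}{(s-r)^{p^*}}\int_{Q_s}v^\beta\qquad\mbox{for }\beta\in\cB .
\]
Fix $\beta\in\cB$ with $|\beta|\le1$. Let $r_j=r+2^{-j}(s-r)$ and $I_j=\|v^\beta\|_{L^{\kappa^j}(Q_{r_j})}$. Since $\kappa^j\beta\in\cB$, we get $I_{j+1}\le\big[C(2\kappa)^{jp^*}(s-r)^{-p^*}\big]^{\kappa^{-j}}I_j$. As $\sum_{j\ge0}\kappa^{-j}=N$, it follows that
\begin{equation}\label{sup-beta}
\sup_{Q_r}v^\beta\le\frac C{(s-r)^{Np^*}}\int_{Q_s}v^\beta\qquad\mbox{for }\beta\in\cB,\ |\beta|\le1,
\end{equation}
with $C$ independent of $\beta$.

Next, let $c$ be the mean value of $\log v$ in $Q_3$, and let $w$ be either of the functions $\pm(\log v-c)$. By \eqref{frozen} with $\beta=0$ and Poincar\'e inequality, $\int_{Q_3}|w|\le C$. Put $\varphi(r)=\sup_{Q_r}w_+$. It is enough to show that $\varphi(1)\le C$.

Let $1\le r<s\le3$ and assume that $\varphi(s)>1$. We pick $t\in\cB$ such that
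\[
\kappa^{-1}\log\varphi(s)\le t\varphi(s)\le\log\varphi(s).
\]
Then $0<t\le1$. We split $Q_s$ according to whether $w\le\varphi(s)/2$ or not, and find that
\[
\int_{Q_s}e^{tw}\le|Q_3|e^{t\varphi(s)/2}+\frac C{\varphi(s)}e^{t\varphi(s)}\le Ce^{t\varphi(s)/2}.
\]
By \eqref{sup-beta} with $\beta=\pm t$, there holds that $t\varphi(r)\le\log\Gamma+t\varphi(s)/2$, where $\Gamma=C(s-r)^{-Np^*}\ge1$. If $\varphi(s)>\Gamma^{4\kappa}$, this implies that $\varphi(r)\le\frac34\varphi(s)$. Therefore, in all cases,
\[
\varphi(r)\le\tfrac34\varphi(s)+C(s-r)^{-\alpha}\qquad\mbox{for }1\le r<s\le3,
\]
with $\alpha=4\kappa Np^*$. We iterate along the radii $2-\tau^j$, where $\tau<1$ and $\tau^\alpha>\frac34$. Since $\varphi$ is bounded, we obtain $\varphi(1)\le C$.
\end{proof}

We now fix the constants of Theorem \ref{gap-intro}. Let $C_0\ge2$ be twice the constant of Lemma \ref{harnack-M} for $m=2$. Let
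\[
M_0=2C_0^{22},\qquad \ep=\frac{\log2}{\log(2M_0)} .
\]
Given $u$, we say that a box $K$ of level $\lambda$ is \emph{bad} if $10K\subset\Omega$, $\inf_Ku\le\lambda$ and $\sup_Ku>C_0\lambda$.

\begin{lemm}\label{bad}
Assume that $p_+-p_-\le\ep$, and let $u\ge0$ be a weak solution to \eqref{general}. If $K$ is a bad box of level $\lambda$, there is a bad box $K'$ of level at least $2\lambda$ with $10K'\subset9K$.
\end{lemm}

\begin{proof}
By \eqref{rescaling} we may assume that $\lambda=1$ and $K=Q_1$. If $u\le M_0$ in $Q_4$, Lemma \ref{harnack-M} applies with $M=2M_0$ and $m=2$, and it gives $\sup_{Q_1}u\le C_0$. So, $\sup_{Q_4}u>M_0$.

Let $z_0\in Q_1$ be a density point of $\{u<2\}$ and $z_{21}\in Q_4$ a density point of $\{u>M_0\}$. Let $z_1,\dots,z_{20}$ divide the segment between them into equal parts. For $0\le j\le21$ we set
\[
\lambda_j=2C_0^j,\qquad\rho_j=(2\lambda_j)^{-p_+},\qquad K_j=K^{\lambda_j}_{\rho_j}(z_j).
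\]
The half sides of $K_j$ are $\frac12(2\lambda_j)^{-(p_+-p_i)/p_i}$, and they lie in $[\frac14,\frac12]$ by the choice of $\ep$. Thus $10K_j\subset Q_9$, and $K_j\cap K_{j+1}$ has positive measure because $\frac5{21}<\frac14$.

Suppose that no $K_j$ is bad. We have $\inf_{K_0}u\le\lambda_0$. If $\inf_{K_j}u\le\lambda_j$, then $\sup_{K_j}u\le C_0\lambda_j$, so that $\inf_{K_{j+1}}u\le\lambda_{j+1}$ when $j<21$. We arrive at $\sup_{K_{21}}u\le M_0$, against the choice of $z_{21}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap-intro}]
We have to see that there are no bad boxes. If $K$ were one, of level $\lambda$, Lemma \ref{bad} would give for every $n\ge1$ a bad box of level at least $2^n\lambda$ contained in $9K$. Then $u$ would be unbounded in $9K\subset\subset\Omega$, which is impossible.
\end{proof}

\section{Harnack inequality for equations with $\bar p\ge N$}\label{sect-large}

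The result of this section needs no restriction on $p_+-p_-$.

\begin{theo}\label{large}
Assume that $S\le1$. Then, Harnack inequality holds for \eqref{general} with $C=3$ and with $L$ depending only on $N$, $\Lambda$ and the exponents.
\end{theo}

We adapt the classical argument for monotone functions, that goes back to Lebesgue (see \cite{Mf}). It rests on the anisotropic Morrey inequality, whose short proof we include.

\begin{lemm}\label{morrey}
Let $n\ge1$, $q_j>1$ with $\nu=\sum_{j=1}^n1/q_j<1$, and $Q=(-2,2)^n$. For $w\in W^{1,1}(Q)$,
\[
\|w\|_{L^\infty(Q)}\le\|w\|_{L^1(Q)}+C(q_1,\dots,q_n)\sum_j\|\partial_jw\|_{L^{q_j}(Q)} .
\]
\end{lemm}

\begin{proof}
For $x\in Q$ and $k\ge0$, let $P_k(x)\subset Q$ be the box with a vertex at $x$ and sides $2^{-k/q_j}$ that points towards the origin. Let $w_k(x)$ be the mean value of $w$ in it. These boxes are nested and $|P_k(x)|=2^{-k\nu}$. By Poincar\'e inequality in $P_k(x)$ and H\"older inequality,
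\[
|w_{k+1}(x)-w_k(x)|\le C\sum_j2^{-k(1-\nu)/q_j}\|\partial_jw\|_{L^{q_j}(Q)} .
\]
We add these estimates, and use that $|w_0|\le\|w\|_{L^1(Q)}$ and $w_k\to w$ in $L^1(Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
By \eqref{rescaling}, we may assume that $u\ge0$ is a solution in $Q_L$ with $\inf_{Q_1}u\le1$. Let $\eta_0\in C_0^\infty(Q_3)$ with $0\le\eta_0\le1$ and $\eta_0=1$ in $Q_2$. For $b=2^{p_+}$ we define
\[
\eta_j(x)=\eta_0\big(b^{-j/p_1}x_1,\dots,b^{-j/p_N}x_N\big),\qquad\eta=\frac1k\sum_{j=0}^{k-1}\eta_j .
\]
The sets $\{\nabla\eta_j\neq0\}$ are disjoint and $\int\Phi(\nabla\eta_j)=b^{j(S-1)}\int\Phi(\nabla\eta_0)\le C$. So, $\int\Phi(\nabla\eta)\le Ck^{1-p_-}$. We take $L=L(k)$ such that $\eta\in C_0^\infty(Q_L)$.

Let $w=\min\{u,4\}$. From \eqref{caccioppoli} with $\gamma=1-p_+$ we get $\int_{Q_2}\Phi(\nabla w)\le Ck^{1-p_-}$. Let $c$ be the mean value of $w$ in $Q_2$. Given $\delta>0$, Poincar\'e inequality allows us to fix $k$, independent of $u$, such that
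\[
\int_{Q_2}\big(|w-c|+\Phi(\nabla w)\big)<\delta .
\]
We work with a representative of $u$ that is absolutely continuous on almost every line parallel to an axis. By Fubini's theorem, for each $i$ there is $r_i\in(1,2)$ such that, on both slices $Q_2\cap\{x_i=\pm r_i\}$, the function $w$ is in $W^{1,1}$, with weak derivatives $\partial_jw$, $j\ne i$, and the integral of $|w-c|+\Phi(\nabla w)$ is less than $\delta$. Since $\sum_{j\ne i}1/p_j<1$, Lemma \ref{morrey} shows that $|w-c|\le\frac12$ almost everywhere on these slices, if $\delta$ is small depending on the exponents.

Let $P=\prod_i(-r_i,r_i)$. If $\pm(u-\ell)\le0$ almost everywhere on $\partial P$ for a constant $\ell$, then $\phi=(\pm(u-\ell))_+\chi_P$ is a test function. By (1) we get $\nabla\phi=0$, so that $\pm(u-\ell)\le0$ in $P$.

If $c\ge2$, we would have $u\ge\frac32$ on $\partial P$ and hence in $Q_1$, which is not the case. So $c<2$. Then $u=w\le\frac52$ on $\partial P$, and $u\le\frac52$ in $Q_1$.
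\end{proof}

\begin{coro}[Liouville theorem]\label{liouville}
Assume that, for given exponents and $\Lambda$, Harnack inequality holds for all the equations \eqref{general}. This is the case under the assumptions of Theorem \ref{gap-intro} or Theorem \ref{large}. Then, every weak solution in $\R^N$ that is bounded from below is constant.
\end{coro}

\begin{proof}
Conditions (1), (2) are not affected if we subtract a constant from $u$. So we may assume that $\inf_{\R^N}u=0$. Given $\lambda>0$, \eqref{harnack} applies to $K_\rho^\lambda(0)$ for all large $\rho$. Hence $u\le C\lambda$ in $\R^N$, and we let $\lambda\to0$.
\end{proof}

\section{Equations with a coefficient that takes two values}\label{sect-flux}

In this section we reduce the construction of solutions to that of a function and a flux that satisfy some inequalities. We treat the elliptic and the parabolic cases together. The ambient space $X$ is $\R^N$ in the first case and $\R^N\times\R$ in the second one. In the elliptic case all the time derivatives below are to be read as zero.

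\begin{prop}\label{flux}
Let $u\ge0$ be continuous in $X$, let $\nabla u$ and $B:X\to\R^N$ be locally bounded, and assume that $u_t=\dv B$ in the sense of distributions in $X$. Let $O\subset X$ be an open set in which $u>0$ and $\nabla u$, $B$ are continuous, and such that $\nabla u=B=0$ almost everywhere outside $O$. Assume that, for a constant $C_1$ and a continuous function $R:O\to(0,\infty)$ with $1/R$ bounded on bounded sets,
\begin{equation}\label{acute}
|\partial_iu|\le C_1R^{-1/p_i},\qquad|B_i|\le C_1R^{1/p_i-1},\qquad B\cdot\nabla u\ge\frac1{C_1R}\qquad\mbox{in }O .
\end{equation}
Then, there exist $\Lambda>1$, a measurable $a:X\to\{\Lambda^{-1},\Lambda\}$ and a continuous weak solution $v$ to $v_t=\dv\big(aT(\nabla v)\big)$ in $X$ such that $u/2\le v\le2u$. Moreover, almost everywhere, $\Phi(\nabla v)\le2\Lambda/R$ in $O$ and $\nabla v=0$ outside $O$.
\end{prop}

For linear equations, the fact that finely layered scalar coefficients can imitate a matrix goes back to \cite{MS}, and exact solutions with two-valued coefficients were built by convex integration in \cite{AFS}. For parabolic convex integration see \cite{MRS}. We follow the Baire category scheme of \cite{K} and \cite{DS}. What is specific to our equation is Lemma \ref{hull}.

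Let $\cC=\{(\xi,\zeta)\in\R^N\times\R^N:\xi\cdot\zeta=0\}$. A set is \emph{lamination convex} if it contains the segment $[w_1,w_2]$ whenever it contains $w_1,w_2$ and $w_1-w_2\in\cC$. Let $G=\{\xi:\xi_i\ne0\mbox{ for all }i\}$. In $G$ the map $T$ is smooth and $DT$ is positive definite. For $\Lambda>1$ and $M>0$ we set
\[
\cK(\Lambda,M)=\big\{(\xi,aT(\xi)):\ \xi\in G,\ \Phi(\xi)<M,\ \Lambda^{-1}<a<\Lambda\big\},
\]
and we call $\cH(\Lambda,M)$ the smallest lamination convex set that contains $\cK(\Lambda,M)$. It is bounded, and it increases with $\Lambda$ and $M$.

\begin{lemm}\label{hull}
The sets $\cH(\Lambda,M)$ are open. Every compact subset of $\{(\xi,\zeta):\xi\cdot\zeta>0\}$ is contained in $\cH(\Lambda,\Lambda)$ for some $\Lambda$.
\end{lemm}

\begin{proof}
We write $\cK,\cH$ for short. Let $(\xi_0,\zeta_0)=(\xi_0,a_0T(\xi_0))\in\cK$, and fix $\delta>0$ with $a_0\pm\delta\in(\Lambda^{-1},\Lambda)$. For $(\xi,a,h)$ close to $(\xi_0,a_0,0)$, the points
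\[
w_\pm=(\xi\pm h,\zeta_\pm),\qquad\zeta_\pm=(a\pm\delta)T(\xi\pm h),
\]
belong to $\cK$. Their midpoint is $(\xi,\zeta)$ and their difference is in $\cC$ if
\[
\tfrac12(\zeta_++\zeta_-)=\zeta,\qquad\tfrac12h\cdot(\zeta_+-\zeta_-)=0 .
\]
This system is satisfied at $(\xi,\zeta,a,h)=(\xi_0,\zeta_0,a_0,0)$. At this point its differential with respect to $(a,h)$ is
\[
(\dot a,\dot h)\mapsto\big(\dot a\,T(\xi_0)+\delta DT(\xi_0)\dot h,\ \delta\,T(\xi_0)\cdot\dot h\big).
\]
If both components vanish, we multiply the first one by $\dot h$ and get $\dot h=0$, and then $\dot a=0$. By the implicit function theorem, the system can be solved for all $(\xi,\zeta)$ near $(\xi_0,\zeta_0)$. So, $\cK$ lies in the interior of $\cH$. This interior is lamination convex, as one sees by translating segments. Hence it is all of $\cH$.

The increasing union $\cH_\infty=\bigcup_\Lambda\cH(\Lambda,\Lambda)$ is open and lamination convex. It remains to prove that it contains every $w=(\xi,\zeta)$ with $\xi\cdot\zeta>0$. Since $(0,e)\in\cC$ for every $e$, we may assume that $\zeta\in G$.

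The function $s\mapsto T^{-1}(s\zeta)\cdot\zeta$ maps $(0,\infty)$ onto itself. So there is $\xi'=T^{-1}(s\zeta)\in G$ with $\xi'\cdot\zeta=\xi\cdot\zeta$. The line through $\xi'$ with direction $\xi-\xi'$ has finitely many points outside $G$, and we choose $\tau>0$ such that $\xi''=\xi+\tau(\xi-\xi')\in G$. As $(\xi''-\xi)\cdot\zeta=0$, the implicit function theorem gives, for small $\ep>0$, a solution $\mu=\mu(\ep)$ to
\[
(\xi''+\mu\zeta-\xi)\cdot\big(\zeta-\ep T(\xi''+\mu\zeta)\big)=0,
\]
with $\mu(\ep)\to0$ as $\ep\to0$. Let $w_1=(\xi''+\mu\zeta,\ep T(\xi''+\mu\zeta))$ and $w_2=w+(w-w_1)/\tau$. Then $w_1\in\cH_\infty$, $w_1-w_2\in\cC$ and $w\in[w_1,w_2]$. Finally, as $\ep\to0$,
\[
w_2\to\Big(\xi',\frac{1+\tau}{\tau s}\,T(\xi')\Big)\in\cH_\infty .
\]
Thus $w_2\in\cH_\infty$ for small $\ep$, and $w\in\cH_\infty$.
\end{proof}

\begin{lemm}\label{cube}
Let $U\subset X$ be an open cube, $W:\overline U\to\cH(\Lambda,M)$ continuous and $\delta>0$. There exist a continuous $\phi$ with $|\phi|\le\delta$ and $\nabla\phi$ bounded, and a bounded field $\Psi$, both vanishing outside $U$, such that $\phi_t=\dv\Psi$ in $X$ and, almost everywhere in $U$,
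\[
W+(\nabla\phi,\Psi)\in\cK^*:=\big\{(\xi,aT(\xi)):\ \Phi(\xi)\le M,\ a\in\{\Lambda^{-1},\Lambda\}\big\}.
\]
\end{lemm}

\begin{proof}
Let $\cH=\cH(\Lambda,M)$ and let $d$ be the distance to the compact set $\cK^*$. By a \emph{perturbation} in a cube we mean a field $\omega=(\nabla\phi,\Psi)$ with $\phi,\Psi$ smooth, compactly supported in the cube and such that $\phi_t=\dv\Psi$. Perturbations have mean value zero, since $\int\Psi_i=-\int x_i\phi_t=0$.

Let $U_0$ be the unit cube of $X$. For $\ep>0$, let $\cG_\ep$ be the set of those $w\in\cH$ for which there is a perturbation $\omega$ in $U_0$ such that $w+\omega$ takes values in $\cH$ and $\int_{U_0}d(w+\omega)<\ep$.

\smallskip

\emph{Step 1.} Let $V$ be a continuous map from the closure of a cube $U'$ into $\cH$, and let $E\subset U'$ be compact with $V(E)\subset\cG_\ep$. We claim that there are perturbations $\omega_k=(\nabla\phi_k,\Psi_k)$ in $U'$ such that $\phi_k\to0$ uniformly, $\omega_k\rightharpoonup0$ in $L^2$, $V+\omega_k$ takes values in $\cH$ and
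\begin{equation}\label{step1}
\int_{U'}d(V+\omega_k)\le\ep|U'|+|U'\setminus E|\sup_\cH d .
\end{equation}
In fact, $\cH$ is open and $d$ is Lipschitz. So $V(E)$ is covered by finitely many open balls $D$, each with a perturbation $\omega_D=(\nabla\phi_D,\Psi_D)$ in $U_0$ such that $w+\omega_D$ takes values in $\cH$ for all $w\in D$, and $\int_{U_0}\sup_{w\in D}d(w+\omega_D)<\ep$. We tile $X$ with cells of side $1/k$ in space and $1/k^2$ in time. For large $k$, each closed cell that meets $E$ lies in $U'$ and is mapped by $V$ into one of the balls $D$. In such a cell, with corner $(x^0,t^0)$, we put
\[
(\phi_k,\Psi_k)=(k^{-1}\phi_D,\Psi_D)\big(k(x-x^0),k^2(t-t^0)\big),
\]
and in the other cells we put zero. Then \eqref{step1} holds. The $\omega_k$ are uniformly bounded and have mean value zero in every cell, so they tend weakly to zero.

\smallskip

\emph{Step 2.} Let $w_1,w_2\in\cG_\ep$ with $w_1-w_2=(\bar\xi,\bar\zeta)\in\cC$, and $w=\vartheta w_1+(1-\vartheta)w_2$ with $0<\vartheta<1$. We claim that $w\in\cG_{2\ep}$.

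As $N\ge2$, there are a unit vector $\nu$ and $c\in\R$ with $\bar\xi=c\nu$ and $\bar\zeta\cdot\nu=0$. Let $g$ be smooth and periodic, with $-\vartheta\le g''\le1-\vartheta$, and such that $g''$ takes one of these two extreme values except on a small fraction of the period. Let $\chi\in C_0^\infty(U_0)$, $0\le\chi\le1$, be equal to $1$ in a cube that fills most of $U_0$. We define $z=k^{-2}\chi\,g(k\nu\cdot x)$ and
\[
\phi=c\,\partial_\nu z,\qquad\Psi=c\,z_t\,\nu+(\partial_\nu^2z)\,\bar\zeta-(\bar\zeta\cdot\nabla\partial_\nu z)\,\nu .
\]
Then $\phi_t=\dv\Psi$ and
\[
\omega=(\nabla\phi,\Psi)=\chi\,g''(k\nu\cdot x)(w_1-w_2)+O(1/k),
\]
with no error term in the cube where $\chi=1$. The segment $[w_1,w_2]$ is a compact subset of $\cH$. So, for suitable $g,\chi$ and large $k$, the map $V=w+\omega$ takes values in $\cH$, and $V\in\{w_1,w_2\}$ on a compact set $E\subset U_0$ with $|U_0\setminus E|\sup_\cH d<\ep$. The claim follows from Step 1.

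\smallskip

\emph{Step 3.} By Step 2, $\cG=\bigcap_{\ep>0}\cG_\ep$ is lamination convex. A point $(\xi,aT(\xi))$ of $\cK(\Lambda,M)$ lies between two points $(\xi,a_\pm T(\xi))$ of the same set at which $d<\ep$. These two are in $\cG_\ep$ and their difference is in $\cC$. Hence $\cK(\Lambda,M)\subset\cG$, and so $\cG=\cH$.

\smallskip

\emph{Step 4.} Let $\mathcal P_0$ be the set of perturbations $\omega=(\nabla\phi,\Psi)$ in $U$ such that $|\phi|<\delta$ and $W+\omega$ takes values in $\cH$. It contains $0$ and is bounded in $L^\infty$. Its weak closure $\mathcal P$ in $L^2(U)$ is a compact metrizable space. The inclusion of $\mathcal P$ into $L^2(U)$, with the norm topology in the target, is a pointwise limit of finite rank projections, which are continuous. By Baire's theorem it has a point of continuity $\omega$.

We approximate $\omega$ weakly by elements $\omega'$ of $\mathcal P_0$. By Step 3, we can apply Step 1 to $V=W+\omega'$ with any $\ep$ and any compact $E\subset U$. In this way we get $\omega_j=(\nabla\phi_j,\Psi_j)\in\mathcal P_0$ with $\omega_j\rightharpoonup\omega$ and $\int_Ud(W+\omega_j)\to0$. By the choice of $\omega$ the convergence is strong. So, $W+\omega\in\cK^*$ almost everywhere.

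The functions $\phi_j$ are uniformly Lipschitz in $x$. In the parabolic case, mollifying in $x$ at scale $r$ and using $\partial_t\phi_j=\dv\Psi_j$ we get $|\phi_j(x,t)-\phi_j(x,t')|\le C(r+|t-t'|/r)$ for every $r>0$. Thus, a subsequence converges uniformly to a function $\phi$, and $\omega=(\nabla\phi,\Psi)$, extended by zero, has all the stated properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flux}]
For $\tau>0$, the linear map
\[
J_\tau(\xi,\zeta)=\big((\tau^{1/p_i}\xi_i)_i,(\tau^{1-1/p_i}\zeta_i)_i\big)
\]
multiplies $\xi\cdot\zeta$ by $\tau$ and takes $\cK(\Lambda,M)$ onto $\cK(\Lambda,\tau M)$. So it takes $\cH(\Lambda,M)$ onto $\cH(\Lambda,\tau M)$. By \eqref{acute}, the values of $J_R(\nabla u,B)$ in $O$ lie in a compact subset of $\{\xi\cdot\zeta>0\}$. By Lemma \ref{hull} there is one $\Lambda$ such that $(\nabla u,B)\in\cH(\Lambda,\Lambda/R)$ at every point of $O$.

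Up to a null set, $O$ is a disjoint union of open dyadic cubes $U_k$ with $\overline U_k\subset O$ and $\sup_{U_k}R\le2\inf_{U_k}R$. We apply Lemma \ref{cube} in $U_k$ with
\[
W=(\nabla u,B),\qquad M=\Lambda/\inf_{U_k}R,\qquad\delta=\min\big\{2^{-k},\tfrac12\inf_{U_k}u\big\},
\]
and obtain $\phi_k,\Psi_k$. Let $v=u+\sum_k\phi_k$ and $\widetilde B=B+\sum_k\Psi_k$. The first series converges uniformly, so that $v$ is continuous, and $u/2\le v\le2u$. Almost everywhere in $U_k$ we have $\Phi(\nabla u+\nabla\phi_k)\le2\Lambda/R$ and $B+\Psi_k=aT(\nabla u+\nabla\phi_k)$, with a measurable $a\in\{\Lambda^{-1},\Lambda\}$. In particular, the partial sums of $\sum\nabla\phi_k$ and $\sum\Psi_k$ are locally uniformly bounded. By dominated convergence, $\nabla v=\nabla u+\sum\nabla\phi_k$ and $v_t=\dv\widetilde B$ in $X$. Outside $O$ we have $\nabla v=\widetilde B=0$ almost everywhere, and there we put $a=\Lambda$.
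\end{proof}

\section{Nonnegative entire solutions to elliptic equations with $\bar p<N$}\label{sect-elliptic}

The following result completes the proof of Theorem \ref{main}.

\begin{theo}\label{elliptic}
Assume that $p_-<p_+$ and $S>1$. There exist $\Lambda>1$, a measurable $a:\R^N\to\{\Lambda^{-1},\Lambda\}$ and a Lipschitz continuous weak solution $v\ge0$ to \eqref{model} in $\R^N$ that is unbounded and vanishes exactly on the subspace
\[
\Sigma=\{x:\ x_j=0\mbox{ whenever }p_j=p_+\}.
\]
\end{theo}

Let $q=p_+$, $I=\{i:p_i<q\}\neq\emptyset$ and $r(x)=\sum_{j\notin I}|x_j|^q$. We define $u(x)\ge0$ by
\begin{equation}\label{def-u}
u^q+\sum_{i\in I}u^{q-p_i}|x_i|^{p_i}=r(x).
\end{equation}
The left hand side increases strictly from $0$ to $\infty$ with $u$. So $u$ is well defined and continuous, it vanishes exactly on $\Sigma$, and it is of class $C^1$ in $O=\R^N\setminus\Sigma$. On the $x_N$ axis, $u=|x_N|$. In $O$ we put
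\[
z=\frac xu,\qquad R=\frac r{u^q}=1+\sum_{i\in I}|z_i|^{p_i},\qquad D=q+\sum_{i\in I}(q-p_i)|z_i|^{p_i}.
\]
Observe that $R\ge1$, $D\ge q$, $D\asymp R$, and $|z_i|\le R^{1/p_i}$ for $i=1,\dots,N$. We will use the vector field $Z(x)=(x_1/p_1,\dots,x_N/p_N)$.

\begin{lemm}\label{gradient}
In $O$ there holds that
\[
|\partial_iu|\le CR^{-1/p_i},\qquad x\cdot\nabla u=u,\qquad Z\cdot\nabla u=\frac uD .
\]
In particular, $u$ is Lipschitz continuous in $\R^N$.
\end{lemm}

\begin{proof}
Equation \eqref{def-u} says that $F(x/u)=1$, where $F(z)=\sum_{j\notin I}|z_j|^q-\sum_{i\in I}|z_i|^{p_i}$. We have $z\cdot\nabla F(z)=qR-\sum_{i\in I}p_i|z_i|^{p_i}=D$. So, by differentiation, $\nabla u=\nabla F(z)/D$. The three statements follow, since $|\partial_iF(z)|\le p_iR^{1-1/p_i}$ and $Z(z)\cdot\nabla F(z)=F(z)=1$.
\end{proof}

\begin{lemm}\label{field}
Let $B=0$ on $\Sigma$ and
\begin{equation}\label{def-B}
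B_i=\frac{z_i}R\Big(S-1+\frac{q-1}D-\frac{N-1}{p_i}\Big)\quad\mbox{in }O .
\end{equation}
Then $\dv B=0$ in the sense of distributions in $\R^N$. Moreover, in $O$,
\[
|B_i|\le CR^{1/p_i-1},\qquad B\cdot\nabla u\ge\frac1R\min\Big\{S-1,\ S-\frac Nq\Big\}.
\]
\end{lemm}

\begin{proof}
The bound on $B_i$ is clear. Let $\psi=u^{q-1}/r=1/(uR)\in C^1(O)$. Since $x\cdot\nabla r=qr$ and $Z\cdot\nabla r=r$, Lemma \ref{gradient} gives
\[
\dv(\psi x)=(N-1)\psi,\qquad\dv(\psi Z)=\Big(S-1+\frac{q-1}D\Big)\psi .
\]
Hence $B=\dv(\psi Z)\,x-\dv(\psi x)\,Z$. Equivalently,
\[
B_i=\sum_j\partial_j\big(\psi\,(x_iZ_j-x_jZ_i)\big).
\]
The matrix in this formula is skew-symmetric, so that $\dv B=0$ in the sense of distributions in $O$.

If $x$ tends to a point of $\Sigma\setminus\{0\}$, then $u\to0$ and $R\to\infty$, and so $B\to0$. Since $B$ is bounded and $\Sigma$ has codimension at least one, dominated convergence gives
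\[
\frac1\ep\int_{Q_\ell\cap\{\operatorname{dist}(x,\Sigma)<\ep\}}|B|\to0\quad\mbox{as }\ep\to0,\quad\mbox{for every }\ell>0 .
\]
Thus, we can cut off any test function near $\Sigma$, and $\dv B=0$ in $\R^N$.

Finally, again by Lemma \ref{gradient},
\[
R\,B\cdot\nabla u=S-1+\frac{q-1}D-\frac{N-1}D=\Big(1-\frac qD\Big)(S-1)+\frac qD\Big(S-\frac Nq\Big),
\]
and $0<q/D\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{elliptic}]
The two assumptions say precisely that $S-N/q>0$ and $S-1>0$. By Lemmas \ref{gradient} and \ref{field}, we can apply Proposition \ref{flux}. It gives a solution $v$ with $u/2\le v\le2u$, which is Lipschitz continuous because $R\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (d). Then (a) follows from Theorem \ref{gap-intro} if $p_1=p_N$, and from Theorem \ref{large} if $S\le1$. By Corollary \ref{liouville}, (a) implies (b), and (c) is a particular case of (b). If (d) fails, so does (c) by Theorem \ref{elliptic}.
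\end{proof}

\begin{rema}
For the exponents $(2,\dots,2,4)$, $N\ge3$, and $x=(x',x_N)$, we get
\[
2u^2=\sqrt{|x'|^4+4x_N^4}-|x'|^2 .
\]
Where $|x_N|$ is small compared to $|x'|$, $u$ behaves like $x_N^2/|x'|$. Up to a factor, this last function is the unbounded solution of \cite{G}, \cite{Ma} in high dimensions.
\end{rema}

\begin{rema}
The failure of Harnack inequality does not depend on the way we formulated it. Let $x_0\in O$ and $\lambda=v(x_0)$. Along any increasing family of open sets that exhausts $\R^N$, the infimum of $v$ is eventually zero and its supremum tends to infinity. Moreover, the dilations $x_i\mapsto\tau^{1/p_i}x_i$ preserve \eqref{model}, $\Lambda$ and the values of the solution, and they turn a given box $K^\lambda_\rho(x_0)$ into an arbitrarily small box of the same level. So the inequality cannot be recovered by restricting it to small boxes, nor by adding a term that tends to zero with their size, as is done for the $p(x)$-laplacian.
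\end{rema}

\section{Nonnegative entire solutions to parabolic equations}\label{sect-parabolic}

When $S\le1$ there are no stationary counterexamples to \eqref{harnack-par} of the kind just found. We construct instead a solution that grows from zero and then decays back to zero, and whose support never moves.

\begin{theo}\label{eternal}
Assume that $p_-<p_+$ and $p_+>2$. There exist $\Lambda>1$, a measurable $a:\R^N\times\R\to\{\Lambda^{-1},\Lambda\}$ and a continuous weak solution $v$ to \eqref{parabolic} in $\R^N\times\R$, with $\nabla v$ locally bounded, such that $v=0$ for $x_N\le0$ and
\[
0<v(x,t)\le C\Big(\frac{x_N^{p_+}}{1+|t|}\Big)^{\frac1{p_+-2}}\quad\mbox{for }x_N>0 .
\]
\end{theo}

A solution in the variables $(x_1,x_N,t)$ is also a solution in $\R^N\times\R$. So we assume that $N=2$. We call the variables $(x,y)$ and the exponents $p<q$, with $q>2$. The level set $\{u=\lambda\}$ will be a graph $y=Y(\lambda,x,t)$. While the solution decays, the lowest point of this graph moves up. The next lemma gives a profile for which this is more than compensated by the sides, that move down.

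\begin{lemm}\label{profile}
There exist a bounded continuous function $\theta$, a continuous function $g$ and $f,h\in C^1(\R)$, with $h$ compactly supported, such that
\[
f\asymp(1+|w|)^{p/q},\qquad|f'|\le C(1+|w|)^{p/q-1},\qquad g\asymp(1+|w|)^{p/q-p},
\]
\[
\frac{wf'}f=\frac pq(1-\theta),\qquad q-p+(p-2)\theta\asymp1,\qquad-\frac{f\theta}q=g+h' .
\]
\end{lemm}

\begin{proof}
Let $\delta>0$ with $|p-2|\delta<q-p$, and $w_0=2+1/\delta$. Let $\theta:\R\to[-\delta,1]$ be continuous and even, with
\[
\theta=1\ \mbox{ in }[0,\tfrac12],\qquad\theta=-\delta\ \mbox{ in }[1,w_0],\qquad\theta(w)=-\delta(w_0/w)^p\ \mbox{ for }w\ge w_0 .
\]
The expression $q-p+(p-2)\theta$ is affine in $\theta$, and it is positive for $\theta=-\delta$ and for $\theta=1$. We define
\[
f(w)=\exp\Big(\frac pq\int_0^{|w|}\frac{1-\theta(\tau)}\tau\,d\tau\Big).
\]
The statements on $f$ follow, since $\theta(\tau)/\tau$ is integrable at infinity. As $f$ is nondecreasing in $[0,\infty)$,
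\[
\int_0^{w_0}f\theta\le f(1)\big(1-\delta(w_0-1)\big)<0 .
\]
So there is a positive, even, continuous function $g$ that is equal to $-f\theta/q$ for $|w|\ge w_0$ and has the same integral as $-f\theta/q$ in $[0,w_0]$. We take $h(w)=-\int_0^w(g+f\theta/q)$, which vanishes for $|w|\ge w_0$.
\end{proof}

For $\lambda>0$ and $x\in\R$ we define
\begin{equation}\label{def-Y}
Y(\lambda,x,t)=\begin{cases}
\lambda s^{1/q}f(w),\quad\mbox{where }s=\dfrac t{\lambda^2},\ \ w=\dfrac x{\lambda s^{1/p}},&\mbox{if }t\ge1,\\[3mm]
\big(Y(\lambda,x,1)^q+\lambda^{q-2}(1-t)\big)^{1/q}&\mbox{if }t<1,
\end{cases}
\end{equation}
and
\[
R(\lambda,x,t)=\frac{1+|t|}{\lambda^2}+\frac{|x|^p}{\lambda^p}.
\]
The function $Y$ is continuous, and it is of class $C^1$ for $t\ne1$.

\begin{lemm}\label{levels}
For $t\ne1$ there holds that
\begin{equation}\label{Y-bounds}
Y\asymp\lambda R^{1/q},\qquad Y_\lambda\asymp R^{1/q},\qquad|Y_x|\le CR^{1/q-1/p}.
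\end{equation}
Moreover, there are functions $\sigma$ and $H$ such that $\sigma,\sigma_\lambda,H,H_x$ are continuous for $t\ne1$ and
\begin{equation}\label{conservation}
-Y_t=\sigma_\lambda+H_x,\qquad\sigma\asymp R^{1/q-1},\qquad|H|\le CR^{1/p+1/q-1}.
\end{equation}
\end{lemm}

\begin{proof}
Let first $t\ge1$. Then $R\asymp s(1+|w|)^p$, and
\[
\frac{\lambda Y_\lambda}Y=1-\frac2q-\Big(1-\frac2p\Big)\frac{wf'}f=\frac{q-p+(p-2)\theta}q,\qquad Y_x=s^{1/q-1/p}f'(w).
\]
So \eqref{Y-bounds} follows from Lemma \ref{profile}. For $t>1$ we also have $tY_t/Y=\frac1q-\frac{wf'}{pf}=\frac\theta q$. Hence $-Y_t=P+H_x$, with
\[
P=\lambda^{-1}s^{1/q-1}g(w),\qquad H=s^{1/p+1/q-1}h(w).
\]
The bound on $H$ holds because $R\asymp s$ on the support of $h$.

Let now $t<1$, and call $Y_1,R_1$ the values of $Y,R$ at time $1$. The first estimate in \eqref{Y-bounds} follows from $2-t\asymp1+|t|$. The second one holds because $\lambda Y_\lambda/Y$ is a convex combination of $\lambda\partial_\lambda Y_1/Y_1$ and $(q-2)/q$. Since $R_1\le2R$,
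\[
|Y_x|=\Big(\frac{Y_1}Y\Big)^{q-1}|\partial_xY_1|\le CR^{1/q-1}R_1^{1-1/p}\le CR^{1/q-1/p}.
\]
In this range we take $H=0$ and $P=-Y_t=\lambda^{q-2}/(qY^{q-1})$.

In both cases, $P\asymp\lambda^{-1}R^{1/q-1}$. For $0<\mu\le1$,
\[
\mu^{-\min\{p,2\}}R(\lambda,x,t)\le R(\mu\lambda,x,t)\le\mu^{-\max\{p,2\}}R(\lambda,x,t).
\]
Therefore, $\sigma=\int_0^\lambda P(\lambda',x,t)\,d\lambda'$ satisfies $\sigma\asymp R^{1/q-1}$. It is continuous for $t\neq1$ by dominated convergence, as $P\le C\lambda^{1-2/q}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eternal}]
We have seen that $\lambda Y_\lambda\asymp Y$ for every $t$. So $Y(\cdot,x,t)$ is an increasing bijection of $(0,\infty)$. We define $u(x,y,t)$ by $Y(u,x,t)=y$ if $y>0$, and $u=0$ if $y\le0$. By \eqref{Y-bounds},
\begin{equation}\label{decay}
0<u^{q-2}\le\frac{Cy^q}{1+|t|}\quad\mbox{for }y>0 .
\end{equation}
In particular, $u$ is continuous in $\R^2\times\R$. Let $O=\{y>0,\ t\ne1\}$. In this set, with all the functions evaluated at $\lambda=u$,
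\[
\nabla u=\frac{(-Y_x,1)}{Y_\lambda},\qquad u_t=-\frac{Y_t}{Y_\lambda},\qquad\mbox{and we put}\quad B=(0,\sigma)+\frac H{Y_\lambda}(1,Y_x).
\]
Outside $O$ we let $B=0$. The last term of $B$ is orthogonal to $\nabla u$, so that $B\cdot\nabla u=\sigma/Y_\lambda\asymp1/R$. By Lemma \ref{levels},
\[
|u_x|\le CR^{-1/p},\quad|u_y|\le CR^{-1/q},\quad|B_1|\le CR^{1/p-1},\quad|B_2|\le CR^{1/q-1}.
\]
This is \eqref{acute}. Since $1/R\le u^2$, the functions $1/R$, $\nabla u$ and $B$ are bounded on bounded subsets of $O$, and they tend uniformly to zero as $y\to0$.

Let us check the equation. Fix $t\ne1$ and $\varphi\in C_0^\infty(\{y>0\})$, and let $\widetilde\varphi(\lambda,x)=\varphi(x,Y(\lambda,x,t))$. Then $\widetilde\varphi_\lambda=\varphi_yY_\lambda$ and $\widetilde\varphi_x=\varphi_x+\varphi_yY_x$. By the change of variables $y=Y$ and \eqref{conservation},
\[
\int\big(u_t\varphi+B\cdot\nabla\varphi\big)\,dx\,dy=\int\big(-Y_t\widetilde\varphi+\sigma\widetilde\varphi_\lambda+H\widetilde\varphi_x\big)\,dx\,d\lambda=0 .
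\]
So $u_t=\dv B$ in $O$. The equation extends across $\{t=1\}$ because $u$ is continuous, and across $\{y=0\}$ because $B$ tends to zero there. Now the result follows from Proposition \ref{flux} and \eqref{decay}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{par-intro}]
If $p_+\le2$, then $S\ge1/p_-+1/p_+>1$. The function $v$ of Theorem \ref{elliptic} is a stationary solution to \eqref{parabolic}. It is unbounded and it has zeros, so that both inequalities in \eqref{harnack-par} fail for large $\rho$.

If $p_+>2$, we take $v$ from Theorem \ref{eternal} and $x_0=(0,\dots,0,1)$. For $t_0=0$ and large $\rho$ the box meets $\{x_N<0\}$, and the second inequality fails. For the first one, let $t_0>0$ and $\lambda=v(x_0,t_0)$, and choose $\rho$ such that $c\lambda^2\rho=t_0$. The inequality would give $0<v(x_0,0)\le Cv(x_0,t_0)$. This is false for large $t_0$, since the right hand side tends to zero.
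\end{proof}

\end{document}
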